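\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\def\eps{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}

\begin{center}
{\bf\LARGE Strange attractors in the forced van der Pol equation\\[0.2cm] of Cartwright and Littlewood}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{Abstract}
We study the forced van der Pol equation $\ddot x-k(1-x^2)\dot x+x=b\lambda k\sin\lambda t$ for large $k$ and $0<b<2/3$. This is the regime in which Cartwright and Littlewood discovered chaotic solutions in 1945. Their solutions are unstable, and we ask whether the equation can also have a chaotic attractor. The system has three time scales, and its solutions alternate between a long drift and a jump, which a canard may delay. We prove a local result and a global one. The local result describes the transition map along canards of different lengths. The global result says that, for every frequency and every large $k$, there is a set of amplitudes $b$ of positive Lebesgue measure for which the equation has a strange attractor carrying an SRB measure. There are also intervals of amplitudes in which it generically has infinitely many stable subharmonics. Both sets are $O(1/k)$-dense in any compact subinterval of $(0,2/3)$. The equation is not modified and no computer is used.

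\vspace{0.4cm}
\noindent\textbf{Keywords:} Forced van der Pol equation, multiple time scales, canards, strange attractors, SRB measures, Newhouse phenomenon.

\vspace{0.2cm}
\noindent\textbf{AMS Classification:} 34C26 Relaxation oscillations, 34C28 Chaotic behavior, 34E17 Canard solutions, 37D45 Strange attractors.

\section{Introduction}

A \emph{strange attractor} is an invariant set on which the motion is chaotic and which governs a set of initial conditions of positive volume. The second property separates it from a horseshoe, which almost every trajectory leaves. Benedicks and Carleson \cite{BC} constructed such attractors for the H\'enon map. Their analysis was extended to homoclinic bifurcations by Mora and Viana \cite{MV}, and to strongly dissipative maps and kicked oscillators by Wang and Young \cite{WY03,WY08}. Checking the hypotheses of these theories for a given differential equation remains difficult.

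The study of chaos in dissipative systems began with the equation
\begin{equation}\label{vdp}
\ddot x-k(1-x^2)\dot x+x=b\lambda k\sin\lambda t,\qquad \lambda>0,\quad 0<b<\tfrac23,\quad k\gg1 .
\end{equation}
Cartwright and Littlewood \cite{CL,Lit} described its solutions for $b$ outside a sequence of short gaps. They found stable subharmonics of one or two odd orders and, in the second case, a complicated set of unstable solutions. Levinson \cite{Levinson} gave a simpler treatment of a piecewise linear version, which led Smale to the horseshoe \cite{Smale}. Levi \cite{Levi} reduced a smoothed form of Levinson's equation to a circle map. He related the gaps to homoclinic tangencies and to Newhouse's phenomenon of infinitely many sinks \cite{New}.

For the van der Pol nonlinearity itself, Grasman, Nijmeijer and Veling \cite{GNV} derived an interval map by formal asymptotics. Parlitz and Lauterborn \cite{PL} observed chaotic attractors numerically at moderate damping. For slower forcing, the role of canards was explained in \cite{GHW,Bold}, and Haiduc \cite{Hai} gave a computer assisted proof of the existence of hyperbolic horseshoes. The work closest to ours is that of Guckenheimer, Wechselberger and Young \cite{GWY}. They gave conditions under which a forced relaxation oscillator has chaotic attractors, and studied these conditions numerically for a variant of the van der Pol system. As far as we know, the existence of a strange attractor for \eqref{vdp} has remained open.

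The main result of this paper is that \eqref{vdp} has strange attractors throughout the Cartwright--Littlewood regime. We also show that it can have infinitely many stable subharmonics.

The method comes from the analysis of a phantom burster by Krupa, Vidal, Desroches and Cl\'ement \cite{KVDC}. They cut a cycle of a three time scale system into phases, and show that the contraction gathered on the slowest scale outweighs the largest expansion that canards can cause. In their model this collapses the return map to a point and gives a unique stable cycle. Equation \eqref{vdp} also has three time scales, and the same comparison holds. Here, however, the phase of the forcing survives, and the return map collapses to a curve. We show that a short canard folds this curve and that a long canard magnifies the fold. A rescaling of the kind used near homoclinic tangencies \cite{PT} then produces the quadratic family, to which the theorem of \cite{WY08} applies.

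In \S\ref{sec-sys} we describe the phases of the motion and state the main result (Theorem \ref{th-main}). Section \ref{sec-loc} contains the local analysis at the fold (Theorem \ref{th-loc}). In \S\ref{sec-glob} we study the return map and prove Theorem \ref{th-main}. We close with a short conclusion.

\section{The forced oscillator as a three time scale system}\label{sec-sys}

In this section we write \eqref{vdp} as a slow-fast system, describe the solutions that will form the attractor, and state the main theorem.

\subsection{Li\'enard form and symmetry}

Put $\eps=1/k$, $T=2\pi/\lambda$ and
\[
G(x)=\tfrac13(x-1)^2(x+2),\qquad f(x)=G'(x)=x^2-1,\qquad h(t)=b(1-\cos\lambda t).
\]
Then \eqref{vdp} is equivalent to
\begin{equation}\label{sys}
\eps\dot x=u+h(t)-G(x),\qquad \dot u=-\eps x .
\end{equation}
The variable $x$ is fast, the forcing has speed one, and $u$ is slow. We write $y=u+h(t)$. For $0<y<4/3$ the equation $G(x)=y$ has three roots
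\[
X_-(y)<-1<X_0(y)<1<X_+(y).
\]
The outer branches attract and the middle branch repels. The branches $X_0$ and $X_+$ meet at the fold $(x,y)=(1,0)$, where $X_-=-2$ remains analytic.

Let $P$ be the map that advances solutions from time $0$ to time $T$. Since $G(-x)=\frac43-G(x)$ and $h(t+T/2)=2b-h(t)$, the system is invariant under a time shift by $T/2$ combined with
\[
S(x,u)=(-x,\tfrac43-2b-u).
\]
Hence $P=H^2$, where $H$ is the flow from $0$ to $T/2$ followed by $S$.

\subsection{Phases of the motion}

The following description is only a guide. What we need from it is proved later.

\medskip\noindent\textbf{Drift.} The solution oscillates along $X_+(y)$ for a time of order $1/\eps$, while $u$ decreases from $\frac43-2b$ to $0$. It then meets the fold at a multiple of $T$, which we take as time $0$.

\medskip\noindent\textbf{Slice.} If $u(0)$ is very close to a threshold, the solution follows $X_0$ as a canard until some time $\tau$ and then falls to $X_-$. Following Littlewood, we call this a slice. After $S$ is applied, a new drift begins.

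\medskip
Let $b$ be close to $b_0\in(0,2/3)$. Put $h_0(t)=b_0(1-\cos\lambda t)$, $x_0(t)=X_0(h_0(t))$, $x_-(t)=X_-(h_0(t))$ and
\[
A(\tau)=\int_0^\tau(x_0-x_-)\,dt,\qquad J=-\int_0^Tx_-\,dt .
\]
A slice of length $\tau$ lowers $u$ by about $\eps A(\tau)$, compared with an immediate jump. One period on the lower branch raises $u$ by about $\eps J$. The function $X_0$ is decreasing, $X_0(\frac43-y)=-X_0(y)$ and $2b_0<\frac43$. Therefore $x_0(t)+x_0(t+T/2)>0$, which gives $A(T)>J$. So there is a unique $\tau_*\in(0,T)$ with
\begin{equation}\label{taustar}
A(\tau_*)=J .
\end{equation}
A slice of this length delays the next jump by one period. Our attractor consists of solutions that alternate between such slices and slices of length of order $\sqrt{\eps|\log\eps|}$. We fix a time $t_r\in(\tau_*,T)$.

\subsection{The main theorem}

An \emph{SRB measure} is an invariant probability measure with a positive Lyapunov exponent almost everywhere and with absolutely continuous conditional measures on unstable manifolds. We say that \eqref{vdp} \emph{has a strange attractor} if $P$ has a compactly supported ergodic SRB measure with one positive and one negative exponent. The orbits that equidistribute to such a measure fill a set of positive area \cite{PS}.

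\begin{theorem}\label{th-main}
Let $\lambda>0$ and let $\mathcal B\subset(0,2/3)$ be a compact interval. There are constants $k_0$ and $C_0$ such that, for every $k\ge k_0$, every subinterval of $\mathcal B$ of length $C_0/k$ contains
\begin{enumerate}
\item[(i)] a set of positive Lebesgue measure of values of $b$ for which \eqref{vdp} has a strange attractor;
\item[(ii)] an open interval with a residual set of values of $b$ for which \eqref{vdp} has infinitely many asymptotically stable periodic solutions.
\end{enumerate}
\end{theorem}

If the theorem were false, there would be $\eps_j\to0$ and subintervals of length $j\eps_j$ for which the conclusion fails. We may assume that their midpoints converge. It is therefore enough to prove the following.

\begin{quote}
$(\ast)$ Let $\eps\to0$ and $\hat b\to b_0\in(0,2/3)$ along a sequence. Along a subsequence, sets as in (i) and (ii) exist within distance $O(\eps)$ of $\hat b$.
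\end{quote}

From now on limits are taken along this sequence, all values of $b$ tend to $b_0$, and we pass to subsequences freely. The letters $c$ and $C$ denote positive constants independent of $\eps$. The relation $p\asymp q$ means $c\le p/q\le C$.

\section{Passage through the fold}\label{sec-loc}

We shall need three derivatives of the return map. To obtain them from Cauchy's inequalities, we estimate solutions with complex initial values and complex $b$.

\subsection{Local form near the fold}\label{sec-ric}

Set $a=\lambda\sqrt{b_0/2}$. In the variables $t=jT+\sqrt\eps\,s$, $x=1+\sqrt\eps\,\xi$, $u=\eps\mu$, system \eqref{sys} converges on compact sets to
\begin{equation}\label{ric}
\xi'=\mu+a^2s^2-\xi^2,\qquad \mu'=0 .
\end{equation}
This Riccati equation is classical in this context \cite{Lit,KS}. Its solutions are $\xi=\varphi'/\varphi$, where $\varphi''=(\mu+a^2s^2)\varphi$. Let $\varphi_\mu$ be the solution that decays at $-\infty$, and let $\xi_\mu=\varphi_\mu'/\varphi_\mu$. As $s\to-\infty$ we have $\xi_\mu\sim a|s|$, while all other solutions are asymptotic to $-a|s|$. Thus $\xi_\mu$ is the only solution that is positive near $-\infty$. Likewise $-\xi_\mu(-s)$ is the only one that is negative near $+\infty$.

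The lowest eigenvalue of $-\partial_s^2+a^2s^2$ is $a$ on the line, and $3a$ on $(-\infty,0]$ with the Dirichlet condition. Hence $\xi_\mu$ is finite on $(-\infty,0]$ if $\mu>-3a$. If $\mu>-a$, it is finite everywhere and $\xi_\mu\sim as$ as $s\to+\infty$. Finally,
\begin{equation}\label{ximu}
\partial_\mu\xi_\mu(s)=\varphi_\mu(s)^{-2}\int_{-\infty}^s\varphi_\mu^2>0,\qquad \xi_{-a}(s)=-as,\qquad
g:=2\partial_\mu\xi_\mu(0)\big|_{\mu=-a}=\sqrt{\pi/a}.
\end{equation}
By monotonicity in $\mu$, the relation $\xi_\mu\sim as$ is uniform on compact subsets of $\mu>-a$.

\subsection{Upper and middle arcs}

Fix $\theta\in(0,\frac12)$ with $2b_0(1+\theta)<\frac43$. Put $\iota=\min(a,T/4)$, $\rho=\max(y,\eps)^{1/2}$ and
\[
\Pi_+=\{x>1,\ |G(x)-y|\le\theta y\},\qquad \Pi_0=\{|x|<1,\ |G(x)-y|\le\theta y\}.
\]
In $\Pi_+$, for $\eps\le y\le2$, we have $\rho/2\le x-1\le C\rho$ and so $f\ge\rho$. In $\Pi_0$, for $\eps\le y\le 2b_0+o(1)$, we have $-f\asymp\rho$.

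Consider a real solution on $[t_0,nT]$ that starts in $\Pi_+$ with $y\ge c$ and $u\le\frac43-2b_0+o(1)$. Write $\mu_j=u(jT)/\eps$. We call it an \emph{upper arc} if
\begin{equation}\label{adm}
\mu_j\ge-a+T/4\quad\text{for }t_0\le jT<nT,\qquad \mu_n\ge-a-\iota .
\end{equation}
A \emph{middle arc} is a real solution, run backward from $t_r$ to $0$, with
\[
|x(t_r)|<1,\qquad G(x(t_r))=h(t_r)+O(\eps),\qquad u(t_r)=\eps\Big(\mu-\int_0^{t_r}x_0\,dt\Big),\quad \mu\in[-a-\iota,0].
\]

\begin{lemma}\label{lem-arcs}
Along either kind of arc $|x|\le4$. There is a bounded number of windows $|t-jT|\le C\sqrt\eps$ in which $\rho+|x-1|\le C\sqrt\eps$. Outside them $y\ge\eps$, an upper arc lies in $\Pi_+$, and a middle arc lies in $\Pi_0$ and satisfies $|\dot x|\le C$. Moreover:
\begin{enumerate}
\item[(a)] on an upper arc with $\mu_n$ bounded, $x(nT)=1+\sqrt\eps\,(\xi_{\mu_n}(0)+o(1))$;
\item[(b)] on a middle arc, $u(0)=\eps(\mu+o(1))$ and $x(0)=1-\sqrt\eps\,(\xi_\mu(0)+o(1))$.
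\end{enumerate}
\end{lemma}

\begin{proof}
While $|x|\le4$ and $u\ge-C\eps$, we have
\begin{equation}\label{ydot}
|\dot y|\le C\sqrt h+4\eps\le C\rho .
\end{equation}
The function $Q=G(x)-y=-\eps\dot x$ satisfies $\dot Q=-fQ/\eps-\dot y$. On the boundary $|Q|=\theta y$ of either tube, the first term has modulus at least $c\rho^3/\eps$. So there is $R$ such that, as long as $y\ge R\eps$, the tube $\Pi_+$ is forward invariant and $\Pi_0$ is backward invariant. In the same way, $|Q|\le C'\eps$ is backward invariant in $\Pi_0$ for large $C'$.

Take an upper arc and argue one period at a time. The strip $|x|\le4$ is forward invariant while $|y|\le2$, so $u\ge-C\eps$ by \eqref{adm}. For a large constant $R'$, the inequality $y<R\eps$ can hold only if $|t-jT|<R'\sqrt\eps$ and $\mu_j\le R+1$ for some $j$. Rescale near such a time as in \S\ref{sec-ric}. For $s\le-R'$ the solution is in $\Pi_+$, so every limit is a positive solution of \eqref{ric} on $(-\infty,-R']$. The limit is therefore $\xi_\mu$, with $\mu=\lim\mu_j$. Convergence extends forward as far as $\xi_\mu$ is finite. For $j=n$ this gives (a). For $j<n$ we have $\mu\in[-a+T/4,R+1]$, so the solution is back in $\Pi_+$ at $s=R'$ if $R'$ is large. Since $x\ge1-C\sqrt\eps$, the variable $u$ decreases by at least $3T\eps/4$ in each period. Thus only boundedly many windows occur.

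A middle arc stays in $\Pi_0$, with $|Q|\le C'\eps$, down to $t=R'\sqrt\eps$. Hence $x\to x_0$ on $(0,t_r]$, and $u=\eps(\mu+o(1))$ at $t=R'\sqrt\eps$. The rescaled solution converges to a solution of \eqref{ric} that is negative near $+\infty$, namely $-\xi_\mu(-s)$. This is finite for $s\ge0$, and (b) follows.
\end{proof}

We record three consequences. First, an upper arc has $\mu_j\ge\mu_n+3T/4\ge-a+T/2$ for $j<n$. So the first condition in \eqref{adm} holds with room to spare, and we have the following \emph{persistence property}: under a continuous change of the starting point and of $b$, an upper arc remains one as long as $\mu_n>-a-\iota$.

Second, in the $j$th period before the end of an upper arc we have $\rho^2\ge cj\eps$. There are at most $C/\eps$ periods, so
\begin{equation}\label{sum}
\eps\int\frac{dt}{\rho}\le C .
\end{equation}
For arcs of bounded duration the right side can be replaced by $C\sqrt\eps$.

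Third, let $K(s,t)=\exp(\mp\eps^{-1}\int_{[s,t]}f(x))$. The integral is over the unoriented interval between $s$ and $t$, and the minus sign is used for upper arcs. The windows contribute a bounded factor, so
\begin{equation}\label{ker}
K(s,t)\le C\exp\Big(-\frac c\eps\int_{[s,t]}\rho\Big),\qquad
\int\exp\Big(-\frac c\eps\int_{[s,t]}\rho\Big)ds\le\frac{C\eps}{\rho(t)} .
\end{equation}
The second bound holds for every $c>0$. To see this, put $\phi=\eps^{-1}\int_{[s,t]}\rho$, so that $|ds|=\eps\,|d\phi|/\rho(s)$. By \eqref{ydot}, $\rho(t)^2\le\rho(s)^2+C\eps\phi\le\rho(s)^2(1+C\phi)$, and $e^{-c\phi}(1+C\phi)^{1/2}$ is integrable.

\subsection{Perturbation of an arc}

\begin{lemma}\label{lem-pert}
Change the starting values of $x$ and $u$ on an upper or middle arc, and the parameter $b$, by complex numbers of modulus at most $\delta\le c\eps$. The new solution exists on the same real time interval, and the changes $p$ of $x$ and $v$ of $u$ satisfy
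\[
\rho|p|+|v|\le C\delta .
\]
If the arc has bounded duration, $v$ varies by at most $C\sqrt\eps\,\delta$ along it. At an upper arc, the final value $U$ of $u$, as a function of the starting values and of $b$, satisfies
\begin{equation}\label{der}
c\le\partial_uU\le1,\qquad -C\le\partial_bU\le0,\qquad|\partial_xU|\le C\eps^{3/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $b'$ be the change of $b$ and $h_1=1-\cos\lambda t$. Then
\[
\eps\dot p=-f(x)p+v+b'h_1-xp^2-p^3/3,\qquad\dot v=-\eps p .
\]
Let $M$ and $V$ be the running maxima of $\rho|p|$ and $|v|$. While $M\le\eps$, variation of constants and \eqref{ker} give $M\le C(\delta+V+M^2/\eps)$. Hence $M\le2C(\delta+V)$ while $M\le\eps/(2C)$. Also $V\le\delta+\eps\int M/\rho$. Gronwall's inequality and \eqref{sum} give $M+V\le C'\delta$, which closes the argument if $\delta/\eps$ is small. The variation of $v$ is at most $\eps\int M/\rho$, which gives the second assertion.

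For \eqref{der} we use the linearized equations. Let $q$ solve $\eps\dot q=1-fq+\eps^2q^2$ with $q(t_0)=0$. By \eqref{ker} and continuation, $0\le q\le C/\rho$, and so $\eps\int q\le C$. The function $\tilde p=p-qv$ satisfies
\[
\eps\dot{\tilde p}=-(f-\eps^2q)\tilde p+b'h_1,\qquad \dot v=-\eps qv-\eps\tilde p .
\]
The first equation has a positive kernel bounded by $CK$. If only $u$ is varied, then $\tilde p=0$ and $\partial_uU=\exp(-\eps\int q)$. If only $b$ is varied, with $b'=1$, then $0\le\tilde p\le C/\rho$. If only $x$ is varied, by one unit, then $|\tilde p|\le CK(t_0,t)$. Integrating the second equation and using \eqref{sum} and \eqref{ker} gives \eqref{der}.
\end{proof}

\subsection{Coordinates at the fold and statement of the local result}\label{sec-coord}

Fix an integer $L$ with
\begin{equation}\label{L}
L\int_0^T\sqrt{h_0}\,dt\ge16T,
\end{equation}
and a real amplitude $\bar b$, to be chosen in \S\ref{sec-n}. We construct an attracting and a repelling curve in the plane $t=0$.

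Start at time $-(L+\frac12)T$ from $x=X_+(2\bar b)$, with $b=\bar b$. If $u/\eps$ is a large constant, the solution is an upper arc ending at time $0$. By \eqref{der} and persistence, we can lower the starting value of $u$ by $O(\eps)$ until $u(0)=-a\eps$. By Lemma \ref{lem-pert}, the map from the starting value of $u$ to $u(0)$ has derivative $1+O(\sqrt\eps)$ on a complex polydisc of radius $c\eps$. The end points therefore form a holomorphic graph $x=x_a(u,b)$ over
\[
|u+a\eps|<c\eps,\qquad|b-\bar b|<c\eps .
\]
In the same way, the middle arcs with $x(t_r)=X_0(\bar b(1-\cos\lambda t_r))$ and their perturbations end on a holomorphic graph $x=x_r(u,b)$.

Regard $(x_a-1)/\sqrt\eps$ and $(x_r-1)/\sqrt\eps$ as functions of $\mu=u/\eps$ and $(b-\bar b)/\eps$. They are bounded, and by Lemma \ref{lem-arcs} they converge at real points to $\xi_\mu(0)$ and $-\xi_\mu(0)$. By Vitali's theorem they converge with all derivatives. Define
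\[
\eta=x_r(u,b)-x_a(u,b),\qquad d=x_r(u,b)-x .
\]
By \eqref{ximu}, $(\eta,d)$ are coordinates for $|\eta|<c\sqrt\eps$. The repelling curve is $d=0$ and the attracting curve is $d=\eta$. Where $\eta=o(\sqrt\eps)$, the function $u(\eta,b)$ satisfies
\begin{equation}\label{ueta}
u=-a\eps+o(\eps),\qquad\partial_\eta u=-(1+o(1))\sqrt\eps/g,\qquad\partial_bu=o(1).
\end{equation}

Let $b^\circ$ be real with $|b^\circ-\bar b|\le c\eps/2$. Let $x^c(t)$ be the middle arc through $\eta=d=0$ for this amplitude. It is the maximal canard. We consider two kinds of exit time $\tau$, each with a limit $\tau_\infty$ and a final time $t_f$:
\[
\begin{array}{lll}
\text{short slice:}&\tau\to\tau_\infty=0,\quad\tau/\sqrt\eps\to\infty,&t_f=T/2;\\[2pt]
\text{long slice:}&\tau\to\tau_\infty\in(0,t_r),&t_f=3T/2 .
\end{array}
\]
With a small constant $\nu>0$, put
\begin{equation}\label{scales}
\ell=1-x^c(\tau)^2,\qquad\kappa=\frac\eps\ell,\qquad\Theta=3g\sqrt\eps\,\kappa,\qquad
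D=\nu\ell\exp\Big(-\frac1\eps\int_0^\tau\big(1-(x^c)^2\big)dt\Big).
\end{equation}
Then $\ell\asymp\rho(\tau)\asymp\tau$ and $\kappa/\ell=\eps/\ell^2\to0$. The formula for $D$ is a way-in/way-out relation: a solution that starts at distance $D$ from the canard leaves it near time $\tau$. Finally let $\Delta=x_0(\tau_\infty)-x_-(\tau_\infty)>0$. For a short slice $\Delta=3$.

\begin{theorem}\label{th-loc}
Let $\eta^\circ=O(\Theta)$ be real, and consider the solution with data
\begin{equation}\label{data}
\eta=\eta^\circ+\Theta\zeta,\qquad d=Dz,\qquad b=b^\circ+\eps\kappa\beta
\end{equation}
at time $0$. Its value $(x_f,u_f)$ at time $t_f$ extends holomorphically to $|\zeta|,|z-1|,|\beta|<\frac12$. If $(x_f^\circ,u_f^\circ)$ is the value at the centre, then uniformly
\begin{align}
u_f-u_f^\circ&=\eps\kappa\,\big(\Delta\log z-3\zeta+o(1)\big),& x_f-x_f^\circ&=O(\eps\kappa),\label{loc1}\\
u_f^\circ&=-\eps\Big(a+A(\tau_\infty)+\int_0^{t_f}x_-\,dt+o(1)\Big),& x_f^\circ&=X_-(2\bar b)+O(\eps).\label{loc2}
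\end{align}
\end{theorem}

\subsection{Proof of Theorem \ref{th-loc}}

We follow the solution through three stages, along a path in complex time. For real data the path is real, so we obtain a holomorphic extension of the real flow. We write ``const'' for quantities that may depend on $\eps$ but not on $(\zeta,z,\beta)$.

\medskip\noindent\textbf{Departure from the canard.}
Let $(\tilde x,\tilde u)$ be the solution through the repelling curve with the same $u(0)$ and $b$ as ours. By \eqref{ueta} and Lemma \ref{lem-pert}, $|\tilde x-x^c|\le C\sqrt\eps\,\kappa$. Since $\kappa\tau\asymp\eps$,
\begin{equation}\label{close}
\eps^{-1}\int_0^\tau|\tilde x-x^c|\,dt\le C\sqrt\eps .
\end{equation}
The differences $d(t)=\tilde x-x$ and $v=u-\tilde u$ satisfy $d(0)=Dz$, $v(0)=0$ and
\[
\eps\dot d=(1-\tilde x^2)d+\tilde xd^2-d^3/3-v,\qquad\dot v=\eps d .
\]
Write $d=\nu\ell K(t,\tau)Z(t)$ for $0\le t\le\tau$, where $K$ is the kernel of $x^c$. Then $Z(0)=z$ and
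\[
\dot Z=\frac{(x^c)^2-\tilde x^2+d(\tilde x-d/3)}{\eps}\,Z-\int_0^tK(s,t)Z(s)\,ds .
\]
While $|Z|\le2$, the last term is $O(\sqrt\eps)$ by \eqref{ker}, and
\begin{equation}\label{tail}
\eps^{-1}\int_0^t|d|\,ds\le2\nu\ell\eps^{-1}\int_0^tK(s,\tau)\,ds\le C\nu\min\Big(1,\frac{\ell K(t,\tau)}{\rho(t)}\Big).
\end{equation}
With \eqref{close}, this shows that $|Z|\le2$ on $[0,\tau]$ if $\nu$ is small. Since $|\dot x^c|\le C$ near $\tau$, we have $K(\tau-R\kappa,\tau)\to e^{-R}$ for fixed $R\ge0$. Hence
\begin{equation}\label{match}
Z(\tau-R\kappa)=z+O(e^{-R})+o(1).
\end{equation}

Now put $t=\tau+\kappa\sigma$ and $x=x^c(\tau)-\ell W$. For bounded real $\sigma\le0$ we have $W=d/\ell+o(1)$. System \eqref{sys} gives
\[
\frac{dW}{d\sigma}=W+x^c(\tau)W^2-\frac\ell3W^3+\frac{G(x^c(\tau))-u-h(t)}{\ell^2}.
\]
For bounded complex $\sigma$ and $u=O(\eps)$,
\begin{equation}\label{frozen}
G(x^c(\tau))-u-h(t)=O(\eps),
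\end{equation}
because $\eps\dot x^c(\tau)=O(\eps)$ and $h(t)-h(\tau)=O(\tau\kappa)$. So the equation for $W$ converges to an autonomous polynomial equation $W'=W+O(W^2)$, which is analytically linearizable at $0$. Let $W_*$ be its solution with $e^{-\sigma}W_*\to\nu$ as $\sigma\to-\infty$. For small $\nu$, it is holomorphic in $\operatorname{Re}\sigma<2$, with $W_*'\ne0$. By \eqref{match}, $W(\sigma)\to W_*(\sigma+\log z)$, both for real $\sigma\le0$ and on the disc $|\sigma|\le1$.

By Hurwitz's theorem, the solution meets the real level $x_s=x^c(\tau)-\ell W_*(0)>-1$ at a time
\[
t_s=\tau+\kappa(-\log z+o(1)),
\]
which is holomorphic in the data. Using \eqref{close}, and \eqref{tail} for the tail of the integral, we also get
\[
\int_0^{t_s}x\,dt=\int_0^\tau x^c\,dt+x^c(\tau)(t_s-\tau)-\ell\kappa\int_{-\infty}^0W_*\,d\sigma+o(\kappa).
\]

\medskip\noindent\textbf{The jump.}
Take the real variable $x$, decreasing from $x_s$ to $-1$, as the independent variable:
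\[
\frac{dt}{dx}=-\frac\eps Q,\qquad\frac{du}{dx}=\frac{\eps^2x}{Q},\qquad Q=G(x)-u-h(t).
\]
On this interval
\[
Q_0(x):=G(x)-G(x^c(\tau))=\int_x^{x^c(\tau)}(1-s^2)\,ds\ge\tfrac14(x^c(\tau)-x)^2\ge c\ell^2 ,
\]
and therefore $\eps\int_{-1}^{x_s}dx/Q_0\le C\kappa$. While $t-\tau=O(\kappa)$ and $u=O(\eps)$, relation \eqref{frozen} gives $Q=Q_0(1+o(1))$. So these two bounds persist down to $x=-1$. The increment of $t$ is $\text{const}+o(\kappa)$ and has size $O(\kappa)$. The increment of $u$ is $\text{const}+o(\eps\kappa)$ and has size $O(\eps\kappa)$. By \eqref{ueta}, $u(0)=\text{const}-3\eps\kappa\zeta+o(\eps\kappa)$. Thus the solution reaches $x=-1$ with
\begin{equation}\label{exit}
t_e=\text{const}+\kappa(-\log z+o(1)),\qquad u_e=\text{const}+\eps\kappa\big(x_0(\tau_\infty)\log z-3\zeta+o(1)\big).
\end{equation}
Moreover $t_e\to\tau_\infty$ and $u_e=-\eps\big(a+\int_0^{\tau_\infty}x_0\,dt+o(1)\big)$.

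\medskip\noindent\textbf{Landing.}
Let $(t_e,u_e,b)$ now range over a small fixed complex neighborhood of $(\tau_\infty,0,b_0)$. Integrate from $x=-1$ along the segment from $t_e$ to $t_f$, whose direction is close to the positive real one. The solution of the fast equation $x'=h_0(\tau_\infty)-G(x)$ that starts at $-1$ tends to $x_-(\tau_\infty)$. By continuous dependence, $p=x-X_-(u+h(t))$ becomes small after a time $O(\eps)$. It satisfies
\[
\eps\dot p=-\big(f(X_-)+O(p)\big)p+O(\eps),
\]
where $f(X_-)$ is close to a real number bounded below by $c$. Hence $|p|\le Ce^{-c|t-t_e|/\eps}+C\eps$ on the segment, and
\[
x_f=X_-(u_e+2b)+O(\eps),\qquad u_f=u_e-\eps\int_{t_e}^{t_f}X_-(u_e+h(t))\,dt+O(\eps^2).
\]
The remainders are holomorphic on a fixed neighborhood, so their derivatives obey the same bounds. In particular
\[
\partial_{t_e}u_f=\eps(x_-(\tau_\infty)+o(1)),\quad\partial_{u_e}u_f=1+O(\eps),\quad\partial_bu_f=O(\eps),\quad\partial_{t_e}x_f=O(\eps).
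\]
Substituting \eqref{exit} gives \eqref{loc1}. The limits of $t_e$ and $u_e/\eps$ give \eqref{loc2}. \qed

\section{Proof of Theorem \ref{th-main}}\label{sec-glob}

\subsection{Length of the drift}\label{sec-n}

By \eqref{loc2}, a short slice followed by $S$ ends near the point
\[
\bar x=-X_-(2\hat b),\qquad\bar u(b)=\tfrac43-2b+\eps\Big(a+\int_0^{T/2}x_-\,dt\Big),
\]
which lies in $\Pi_+$ at time $0$ when $b=\hat b+O(\eps)$. Start from this point with $b=\hat b$. Let $n$ be the largest integer such that $\mu_j\ge-a+T/4$ for $0\le j\le n$. By Lemma \ref{lem-arcs}, $n\asymp1/\eps$ and $\mu_n\le-a+5T$. From now on $U(x,u,b)$ is the value of $u$ after $n$ periods.

By \eqref{der}, $\frac{d}{db}U(\bar x,\bar u(b),b)\le-2c$ as long as the solution is an upper arc. By persistence there is $\bar b=\hat b+O(\eps)$ with
\[
U(\bar x,\bar u(\bar b),\bar b)=-a\eps .
\]
We use this $\bar b$ in \S\ref{sec-coord}. By \eqref{der} and persistence again, there is $c_1>0$ such that all real data with
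\begin{equation}\label{box}
x=\bar x+O(\eps),\qquad|u-\bar u(\bar b)|\le c_1\eps,\qquad|b-\bar b|\le c_1\eps
\end{equation}
give upper arcs that end in the domain of the coordinates $(\eta,d)$.

Let $H_0=H^{2n+1}$ and $H_1=H^{2n+3}$. The map $H_0$ is the flow up to time $T/2$, followed by $S$ and by $n$ periods of drift. The map $H_1$ is the same with $3T/2$ in place of $T/2$. Their composition is $P^{2n+2}$.

\subsection{Contraction during the drift}

A canard expands by at most about $e^{T/\eps}$, since $1-x^2\le1$. The next proposition shows that the drift contracts much more strongly. This is the counterpart of the comparison made in \cite{KVDC}.

\begin{prop}\label{prop-half}
In the setting of Theorem \ref{th-loc}, suppose that $S(x_f^\circ,u_f^\circ)$ and $b^\circ$ satisfy \eqref{box} and give $U=-a\eps+o(\eps)$. Let $(\eta',d')$ be the image of the data \eqref{data} under $H_0$ for a short slice, or under $H_1$ for a long one. It is holomorphic for $|\zeta|,|z-1|,|\beta|<\frac12$. Along a subsequence there are $r,\gamma>0$ such that, uniformly,
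\begin{equation}\label{half}
\frac{\eta'-\eta'^\circ}{\Theta}\longrightarrow r\Big(\frac\Delta3\log z-\zeta\Big)+\gamma\beta,\qquad\quad|d'-\eta'|\le e^{-3T/\eps}.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{loc1}, the data of the drift differ from those of a real upper arc by $O(\eps\kappa)$. So Lemma \ref{lem-pert} gives holomorphy. With Cauchy's inequalities it also bounds the second derivatives of $U$ by $C/\eps$. Let $r$ and $-r'$ be the limits of $\partial_uU$ and $\partial_bU$ at the central arc. By \eqref{der}, $r>0$, $r'\ge0$ and
\[
U-U^\circ=\eps\kappa\big(r(3\zeta-\Delta\log z-2\beta)-r'\beta+o(1)\big).
\]
By \eqref{ueta}, this is the first claim, with $\gamma=(2r+r')/3$.

For the second claim, shift time so that the drift ends at $0$. Compare our solution with the solution that defines $x_a$ and has the same $u(0)$ and $b$. Call their first components $x_1$ and $x_2$. The differences $p$, $v$ satisfy $|p(0)|=|d'-\eta'|$ and
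\[
\eps\dot p=-\tilde fp+v,\qquad v(t)=\eps\int_t^0p\,ds,\qquad\tilde f=\tfrac13(x_1^2+x_1x_2+x_2^2)-1 .
\]
On $[-LT,0]$ put $\rho=\max(h_0,\eps)^{1/2}$. The second bound in \eqref{ker} holds for this weight too. Each $x_i$ is within $o(\rho)$ of a real upper arc on which $u=O(\eps)$. For real arguments $\tilde f\ge(x_1-1)+(x_2-1)$. By Lemma \ref{lem-arcs}, $\operatorname{Re}\tilde f\ge\rho/2$ outside a set of measure $O(\sqrt\eps)$, on which $\tilde f$ and $\rho$ are $O(\sqrt\eps)$.

Let $\omega(t)=\exp\big(-\frac1{4\eps}\int_{-LT}^t\rho\big)$ and $N=\max|p|/\omega$. The kernel of the equation for $p$ is at most $C\omega(t)^2/\omega(s)^2$. Since $\omega$ decreases, $|v(s)|\le\eps LTN\omega(s)$. Therefore
\[
|p(t)|\le C\omega(t)+CN\omega(t)\int_{-LT}^t\frac{\omega(t)}{\omega(s)}\,ds\le C(1+\sqrt\eps N)\,\omega(t).
\]
Thus $N\le2C$, and \eqref{L} gives $|p(0)|\le2Ce^{-4T/\eps}$.
\end{proof}

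\subsection{The short canard and the turning point}

We first choose the short exit time so that $D=\Theta$. By \eqref{scales},
\[
\frac D\Theta=\frac{\nu\ell^2}{3g\,\eps^{3/2}}\exp\Big(-\frac1\eps\int_0^\tau\big(1-(x^c)^2\big)dt\Big),
\]
and the integral is $\asymp\tau^2$. Put $\tau=s\sqrt{\eps|\log\eps|}$. The quotient tends to $\infty$ for a small constant $s$ and to $0$ for a large one. In between, its logarithmic derivative in $\tau$ is $O(1/\ell)-\ell/\eps<0$. So $D=\Theta$ at a unique such time $\tau_0(b)$, which is continuous in $b$.

Follow the point $\eta=d=\Theta$ up to time $T/2$ and apply $S$. By \eqref{loc2} we obtain $(\bar x+O(\eps),\bar u(b)+o(\eps))$. By \eqref{der} and \eqref{ueta}, the value $\eta'$ at the end of the drift has opposite signs at $b=\bar b\pm c_2\eps$, for any small $c_2>0$. Hence $\eta'=0$ at some $b^\circ=\bar b+o(\eps)$.

Let $\kappa_0$ and $\Theta_0$ be the scales \eqref{scales} at $b^\circ$ and $\tau_0(b^\circ)$. Introduce coordinates $(\zeta,w,\beta)$ by
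\begin{equation}\label{zw}
\eta=\Theta_0(1+\zeta),\qquad d-\eta=\Theta_0w,\qquad b=b(\beta):=b^\circ+\eps\kappa_0\beta .
\end{equation}
Write the $\eta$-component of $H_0$ as $\Theta_0\Phi(\zeta,w,\beta)$. By Proposition \ref{prop-half}, on a fixed complex neighborhood of the origin,
\begin{equation}\label{Phi}
\Phi\longrightarrow r\big(\log(1+\zeta+w)-\zeta\big)+\gamma\beta .
\end{equation}
Hence $\Phi(\cdot,0,\beta)$ has a nondegenerate critical point $\zeta_c(\beta)\to0$. It is holomorphic in $\beta$ and real for real $\beta$. The critical value $V(\beta)$ converges to $\gamma\beta$, so it has a real simple zero $\beta_*\to0$. Put $b_*=b(\beta_*)$. At this amplitude the turning point is sent to the maximal canard, up to the error $e^{-3T/\eps}$.

\subsection{The long canard}

Take $b=b_*$ and $\tau$ in a small fixed interval around $\tau_*$. Follow the point $\eta=d=D(\tau)$ up to time $3T/2$ and apply $S$. By \eqref{loc2} we obtain
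\[
\big(\bar x+O(\eps),\ \bar u(\bar b)+\eps(A(\tau)-J)+o(\eps)\big).
\]
By \eqref{taustar} and \eqref{der}, the values of $\eta'$ at the two ends of the interval have opposite signs and modulus at least $c\sqrt\eps$. Since $\Theta_0=o(\sqrt\eps)$, there is $\tau_1\to\tau_*$ for which
\begin{equation}\label{back}
\eta'=\Theta_0\big(1+\zeta_c(\beta_*)\big).
\end{equation}
Let $\kappa_1,\Theta_1,D_1$ be the scales \eqref{scales} at $b_*$ and $\tau_1$. Then $\kappa_1\asymp\eps$ and
\[
\Theta_1\asymp\eps^{3/2},\qquad\Theta_0\asymp\eps|\log\eps|^{-1/2},\qquad ce^{-t_r/\eps}\le D_1\le e^{-c/\eps}.
\]
Let $E(\eta,d,b)$ be the $\eta$-component of $H_1$. Proposition \ref{prop-half} applies to it with centre $(D_1,D_1,b_*)$ and constants $r_1,\gamma_1,\Delta_1$.

We now close the orbit of the turning point. For real $z$ near $1$, solve $\Theta_0V(\beta)=D_1z$ for $\beta=\beta(z)$. The difference $\beta(z)-\beta_*$ is exponentially small. So \eqref{half} and \eqref{back} give
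\[
\Theta_1^{-1}\Big[E\big(D_1z,D_1z,b(\beta(z))\big)-\Theta_0\big(1+\zeta_c(\beta(z))\big)\Big]\longrightarrow\frac{r_1\Delta_1}{3}\log z .
\]
The left side therefore vanishes at some $z^\sharp\to1$. With $\beta^\sharp=\beta(z^\sharp)$, $\zeta^\sharp=\zeta_c(\beta^\sharp)$, $b^\sharp=b(\beta^\sharp)$ and $\eta^\sharp=D_1z^\sharp$, we have the exact relations
\begin{equation}\label{cycle}
\partial_\zeta\Phi(\zeta^\sharp,0,\beta^\sharp)=0,\qquad\Theta_0\Phi(\zeta^\sharp,0,\beta^\sharp)=\eta^\sharp,\qquad E(\eta^\sharp,\eta^\sharp,b^\sharp)=\Theta_0(1+\zeta^\sharp).
\end{equation}
The expansion along the long canard is $\Lambda=\partial_dE(\eta^\sharp,\eta^\sharp,b^\sharp)$. By \eqref{half}, $\Lambda\asymp\Theta_1/D_1$, so that
\begin{equation}\label{Lam}
e^{c/\eps}\le\Lambda\le e^{T/\eps}.
\end{equation}

\subsection{Assembling the return map}

\begin{prop}\label{prop-ren}
There are real analytic coordinates $(X,Y)$, depending on $b$, and an affine parametrization $b=b_\alpha$, in which $P^{2n+2}$ converges to
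\[
F_\alpha(X,Y)=\big(\alpha-X^2+Y/20,\ 0\big).
\]
The convergence holds with all derivatives on bounded sets of $(X,Y,\alpha)$, and $b_\alpha=\hat b+O(\eps)$ there.
\end{prop}

\begin{proof}
In \eqref{zw} put
\[
\zeta=\zeta^\sharp+\frac{2X}{r\Lambda},\qquad w=\frac{Y}{10r^2\Lambda^2},\qquad\beta=\beta^\sharp+\frac{2\alpha}{r\gamma\Lambda^2},
\]
and let $(X,Y,\alpha)$ range over a bounded complex set. By \eqref{Phi}, the derivatives $\partial_\zeta^2\Phi$, $\partial_w\Phi$ and $\partial_\beta\Phi$ at $(\zeta^\sharp,0,\beta^\sharp)$ tend to $-r$, $r$ and $\gamma$. Let $(\eta_1,d_1)$ be the image under $H_0$. Taylor's formula and \eqref{cycle} give
\[
\eta_1-\eta^\sharp=\frac{2\Theta_0}{r\Lambda^2}\big(\alpha-X^2+Y/20+o(1)\big).
\]
By \eqref{Lam}, $e^{-3T/\eps}=o(\Theta_0\Lambda^{-2})$. So the same formula holds for $d_1-\eta^\sharp$.

Now apply $H_1$. In the scaled variables \eqref{data} of the long slice, the increments from $(\eta^\sharp,\eta^\sharp,b^\sharp)$ are $O(\Theta_0/(\Theta_1\Lambda))$ in $z$, and $O(\Theta_0/(\Theta_1\Lambda^2))$ in the other two variables. For the parameter we have used $\kappa_0/\kappa_1=\Theta_0/\Theta_1$. In these variables $E/\Theta_1$ has bounded first and second derivatives. So the image $(\eta_2,d_2)$ satisfies
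\[
\eta_2-\Theta_0(1+\zeta^\sharp)=\Lambda(d_1-\eta^\sharp)+O\Big(\frac{\Theta_0^2}{\Theta_1\Lambda^2}+\frac{\Theta_0}{\Lambda^2}\Big)
=\frac{2\Theta_0}{r\Lambda}\big(\alpha-X^2+Y/20+o(1)\big).
\]
Thus the new value of $X$ is $\alpha-X^2+Y/20+o(1)$. The new value of $Y$ is $10r^2\Lambda^2(d_2-\eta_2)/\Theta_0=o(1)$. The maps are holomorphic, so their derivatives converge as well.
\end{proof}

\medskip\noindent\textbf{Strange attractors.}
We use the main theorem of Wang and Young \cite[\S1]{WY08}. Let $I$ be a compact interval and $\mathcal R=I\times[-1,1]$. Let $\psi_\alpha:\mathcal R\to\operatorname{int}I$ be a $C^3$ family and $f_\alpha=\psi_\alpha(\cdot,0)$. Assume that for some $\alpha^*$:
\begin{enumerate}
\item[(a)] $f_{\alpha^*}$ belongs to their class of Misiurewicz maps, which includes quadratic maps whose critical point falls on a repelling fixed point;
\item[(b)] each critical value and the point that continues it with the same itinerary have different derivatives in $\alpha$ at $\alpha^*$;
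\item[(c)] $\partial_Y\psi_{\alpha^*}(X,0)\ne0$ at each critical point $X$.
\end{enumerate}
Then every family of embeddings $\mathcal R\to\mathcal R$ that is close enough to $(\psi_\alpha,0)$, in the $C^3$ norm in $(X,Y,\alpha)$, has an SRB measure for a set of $\alpha$ of positive measure.

Take $\psi_\alpha=\alpha-X^2+Y/20$, $I=[-1.7,1.7]$ and $\alpha\in[1.5,1.6]$. The values of $\psi_\alpha$ lie in $[-1.44,1.65]$, and (c) is clear. The fixed point $q(\alpha)=\frac12(\sqrt{1+4\alpha}-1)$ of $f_\alpha$ is repelling. The function $f_\alpha^2(0)+q(\alpha)=\alpha-\alpha^2+q(\alpha)$ is positive at $1.5$, negative at $1.6$, and has negative derivative. At its zero $\alpha^*$ the critical orbit is $0\mapsto\alpha^*\mapsto-q\mapsto q$, which gives (a). The critical value is $\alpha$ and its continuation is $\sqrt{\alpha+q(\alpha)}$. Since the zero is simple, (b) holds.

By Proposition \ref{prop-ren}, for small $\eps$ the map $P^{2n+2}$ embeds $\mathcal R$ in itself and has an SRB measure there for a set of $b$ of positive measure. Its Jacobian on $\mathcal R$ tends to $0$, so the second exponent is negative. The measure has an ergodic component that is again SRB \cite{Led}. Averaging the images of this component under $P^j$, $0\le j<2n+2$, gives an ergodic SRB measure for $P$ with exponents of the same signs. This proves part (i) of $(\ast)$.

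\medskip\noindent\textbf{Infinitely many stable subharmonics.}
We use the theorem of Newhouse \cite{New} in the one-parameter form given by Robinson \cite{Rob}. Suppose that a smooth family of surface diffeomorphisms has a saddle whose multipliers have product of modulus less than one, and a quadratic homoclinic tangency of this saddle that unfolds with nonzero speed. Then, arbitrarily near the parameter of tangency, there is an interval with a residual set of parameters having infinitely many sinks. The statement concerns only a neighborhood of the homoclinic orbit, so it applies to embeddings.

For $\alpha$ near $2$, the map $F_\alpha$ has the fixed point $(-q_1,0)$, where $q_1=\frac12(1+\sqrt{1+4\alpha})$. Its multipliers are $2q_1>1$ and $0$. Its local unstable manifold lies on the $X$-axis, and an iterate maps a piece of it diffeomorphically onto $\{(s,0):|s|\le\frac12\}$. The preimage of its local stable manifold contains an arc through $(q_1,0)$ transverse to the $X$-axis. The horizontal displacement of $F_\alpha(s,0)$ from this arc is
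\[
\alpha-s^2-q_1(\alpha).
\]
This has a nondegenerate maximum in $s$. The maximal value vanishes at $\alpha=2$, with derivative $2/3$.

Local invariant manifolds of a hyperbolic fixed point depend continuously in $C^2$, jointly with the parameter, on the map, whether or not the map is invertible. Hence, for small $\eps$, the map $P^{2n+2}$ has a saddle with multipliers near $4$ and $0$, and a displacement function $C^2$-close to the one above. At some $\alpha$ near $2$ it therefore has a quadratic homoclinic tangency that unfolds with nonzero speed. The resulting sinks are asymptotically stable periodic solutions of \eqref{vdp}. This proves part (ii) of $(\ast)$, and Theorem \ref{th-main}. \qed

\section{Conclusion}

We have shown that the equation of Cartwright and Littlewood has strange attractors, and can have infinitely many stable subharmonics, for every frequency and all large $k$. The local result gives a logarithmic law for the passage along a canard. For canards of length of order $\sqrt{\eps|\log\eps|}$, this law balances the direct dependence on the slow variable and creates a quadratic turning point. The global result combines this turning point with the expansion along a long canard and the stronger contraction during the drift.

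The proof also describes the solutions on the attractor. They alternate between half-cycles of $n+\frac12$ and $n+\frac32$ forcing periods, with $n\asymp k$. These are the half-periods of two consecutive odd subharmonics. Every second jump is delayed by a canard whose length is given in the limit by \eqref{taustar}.

The parameter windows and trapping regions that we construct are exponentially small in $k$, so these attractors would be hard to find by direct simulation. We have not estimated the total measure of the amplitudes that give a strange attractor, nor classified all attractors in the gaps. Both questions would also require an analysis of the canards that return to the upper branch.

\begin{thebibliography}{99}

\bibitem{BC} M.~Benedicks and L.~Carleson. The dynamics of the H\'enon map. {\em Ann. of Math.}, 133:73--169, 1991.

\bibitem{Bold} K.~Bold, C.~Edwards, J.~Guckenheimer, S.~Guharay, K.~Hoffman, J.~Hubbard, R.~Oliva, and W.~Weckesser. The forced van der Pol equation II: Canards in the reduced system. {\em SIAM J. Appl. Dyn. Syst.}, 2:570--608, 2003.

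\bibitem{CL} M.~L. Cartwright and J.~E. Littlewood. On non-linear differential equations of the second order I. {\em J. London Math. Soc.}, 20:180--189, 1945.

\bibitem{GNV} J.~Grasman, H.~Nijmeijer, and E.~J.~M. Veling. Singular perturbations and a mapping on an interval for the forced van der Pol relaxation oscillator. {\em Physica D}, 13:195--210, 1984.

\bibitem{GHW} J.~Guckenheimer, K.~Hoffman, and W.~Weckesser. The forced van der Pol equation I: The slow flow and its bifurcations. {\em SIAM J. Appl. Dyn. Syst.}, 2:1--35, 2003.

\bibitem{GWY} J.~Guckenheimer, M.~Wechselberger, and L.-S. Young. Chaotic attractors of relaxation oscillators. {\em Nonlinearity}, 19:701--720, 2006.

\bibitem{Hai} R.~Haiduc. Horseshoes in the forced van der Pol system. {\em Nonlinearity}, 22:213--237, 2009.

\bibitem{KS} M.~Krupa and P.~Szmolyan. Extending slow manifolds near transcritical and pitchfork singularities. {\em Nonlinearity}, 14:1473--1491, 2001.

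\bibitem{KVDC} M.~Krupa, A.~Vidal, M.~Desroches, and F.~Cl\'ement. Mixed-mode oscillations in a multiple time scale phantom bursting system. arXiv:1202.2705, 2012.

\bibitem{Led} F.~Ledrappier. Propri\'et\'es ergodiques des mesures de Sina\"\i. {\em Publ. Math. IHES}, 59:163--188, 1984.

\bibitem{Levi} M.~Levi. Qualitative analysis of the periodically forced relaxation oscillations. {\em Mem. Amer. Math. Soc.}, 32(244), 1981.

\bibitem{Levinson} N.~Levinson. A second order differential equation with singular solutions. {\em Ann. of Math.}, 50:127--153, 1949.

\bibitem{Lit} J.~E. Littlewood. On non-linear differential equations of the second order III, IV. {\em Acta Math.}, 97:267--308 and 98:1--110, 1957.

\bibitem{MV} L.~Mora and M.~Viana. Abundance of strange attractors. {\em Acta Math.}, 171:1--71, 1993.

\bibitem{New} S.~Newhouse. The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms. {\em Publ. Math. IHES}, 50:101--151, 1979.

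\bibitem{PT} J.~Palis and F.~Takens. {\em Hyperbolicity and Sensitive Chaotic Dynamics at Homoclinic Bifurcations}. Cambridge University Press, 1993.

\bibitem{PL} U.~Parlitz and W.~Lauterborn. Period-doubling cascades and devil's staircases of the driven van der Pol oscillator. {\em Phys. Rev. A}, 36:1428--1434, 1987.

\bibitem{PS} C.~Pugh and M.~Shub. Ergodic attractors. {\em Trans. Amer. Math. Soc.}, 312:1--54, 1989.

\bibitem{Rob} C.~Robinson. Bifurcation to infinitely many sinks. {\em Comm. Math. Phys.}, 90:433--459, 1983.

\bibitem{Smale} S.~Smale. Differentiable dynamical systems. {\em Bull. Amer. Math. Soc.}, 73:747--817, 1967.

\bibitem{WY03} Q.~Wang and L.-S. Young. Strange attractors in periodically-kicked limit cycles and Hopf bifurcations. {\em Comm. Math. Phys.}, 240:509--529, 2003.

\bibitem{WY08} Q.~Wang and L.-S. Young. Toward a theory of rank one attractors. {\em Ann. of Math.}, 167:349--480, 2008.

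\end{thebibliography}
\end{document}
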